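\documentclass[10pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\tv}{\tilde v}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Failure of soliton resolution]{Expanding rings and the failure of soliton resolution for the mass-subcritical NLS}
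\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing mass-subcritical NLS in dimensions $d\geq 2$. For every power in this range, we construct a radial solution of finite mass, energy, and variance that contains no soliton and emits no radiation. Thus soliton resolution fails, even in its weak form and even along a sequence of times. The mass of the solution stays in a thin expanding ring, and we find the threshold power for such a ring to escape at positive speed.
\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of solutions to the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=-|u|^pu,\qquad u(0)\in H^1(\R^d),
\end{equation}
where $d\geq2$ and $0<p<\frac4d$. These are the \emph{mass-subcritical} powers, for which the scaling exponent $s_c=\frac d2-\frac2p$ is negative. The mass and energy
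\[
M(u)=\int|u|^2\,dx,\qquad E(u)=\int\tfrac12|\nabla u|^2-\tfrac1{p+2}|u|^{p+2}\,dx
\]
are conserved, and they make every solution global and bounded in $H^1$.

The \emph{soliton resolution conjecture} (see \cite{Soffer,TaoBAMS}) predicts that
\begin{equation}\label{SR}
u(t)=e^{it\Delta}u_++\sum_{j=1}^Jw_j(t,\cdot-x_j(t))+o_{L^2}(1)\qquad\text{as }t\to\infty.
\end{equation}
Its precise form concerns generic data and asks that the $w_j$ be solitons. Its weak form concerns all bounded solutions and asks only that each $w_j(t)$ remain in a compact set. For $p\leq\frac2d$ the radiation needs at least a phase correction (cf.\ \cite{Barab}). For the short-range powers $\frac2d<p<\frac4d$ there is no such obstruction, and to our knowledge the weak form has been open in every dimension $d\geq2$, even for radial data.

We show that it is false throughout this range. Let $\Sigma=\{f\in H^1:|x|f\in L^2\}$, let $Q$ be the \emph{one-dimensional} ground state, and set
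\begin{equation}\label{beta}
\beta:=\tfrac{2(d-1)p}{4-p}.
\end{equation}
Then $\beta<2$ is equivalent to $p<\frac4d$, and $\beta<1$ is equivalent to $p<\frac4{2d-1}$.

\begin{theorem}[Expanding rings]\label{T:main}
Let $d\geq2$, $0<p<\frac4d$, and $m>0$. Suppose that either
\begin{itemize}
\item[(a)] $E_0=0$, in which case we set $\kappa=\frac2{2+\beta}$, or
\item[(b)] $E_0>0$ and $p<\frac4{2d-1}$, in which case we set $\kappa=1$.
\end{itemize}
Then there are a radial solution $u\in C(\R;\Sigma)$ to \eqref{nls} with mass $m$ and energy $E_0$, and real functions $\lambda,R,v,\theta$ of $t$, such that
\[
\lim_{t\to\infty}\Bigl\|u(t)-\lambda^{-\frac2p}e^{i\theta+iv(|x|-R)}Q\bigl(\tfrac{|x|-R}{\lambda}\bigr)\Bigr\|_{H^1(\R^d)}=0.
\]
Both $t^{-\kappa}R$ and $R^{-\beta/2}\lambda$ converge to positive limits.
\end{theorem}

For the quadratic equation in three dimensions, for example, case (a) gives a ring of radius $t^{3/5}$ and thickness $t^{2/5}$.

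\begin{corollary}[Failure of soliton resolution]\label{C:main}
Let $u$ be as in Theorem~\ref{T:main}. For every $g\in L^2(\R^d)$,
\begin{equation}\label{orth}
\lim_{t\to\infty}\ \sup_{\rho>0,\ x_0\in\R^d}\int|u(t,x)|\,\rho^{-\frac d2}\bigl|g\bigl(\tfrac{x-x_0}\rho\bigr)\bigr|\,dx=0.
\end{equation}
Consequently, \eqref{SR} does not hold along any sequence $t_n\to\infty$, for any $u_+\in L^2$ and any $w_j$ with precompact orbits in $L^2$. This remains so if each term in \eqref{SR} may be multiplied by an arbitrary function of modulus one.
\end{corollary}

\begin{remark}
As $m$ is arbitrary, these solutions can be taken as small as we like in $H^1$. They are special solutions, and we expect them to be unstable under non-radial perturbations. We make no claim about the conjecture for generic data.
\end{remark}

Our second result shows that the threshold in case (b) cannot be raised. We do not settle the endpoint $p=\frac4{2d-1}$.

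\begin{theorem}[No fast rings]\label{T:ext}
Let $d\geq2$ and $\frac4{2d-1}<p<\frac4d$. For every radial solution $u$ to \eqref{nls} there exists $u_+\in H^1$ such that
\[
\lim_{t\to\infty}\|u(t)-e^{it\Delta}u_+\|_{L^2(|x|\geq\sigma t)}=0\qquad\text{for all }\sigma>0.
\]
\end{theorem}

Corollary~\ref{C:main} should be compared with the known positive results. Tao \cite{TaoAttr} proved the weak form of the conjecture for all bounded solutions when $d\geq5$ and $\frac4d<p<\frac4{d-2}$. For the radial energy-critical wave equation in three dimensions, Duyckaerts, Kenig, and Merle \cite{DKM} obtained a resolution for all global solutions. For the defocusing counterpart of \eqref{nls} with short-range power, every solution with data in $\Sigma$ scatters \cite{TY,BGTV}; see \cite{ShenWu} for weaker weights.

The decompositions of Tao \cite{TaoRad} and of Liu and Soffer \cite{LiuSoffer}, which are of the same type as Theorem~\ref{T:ext}, leave room for a non-radiative component that spreads slowly. Soffer and Wu \cite{SofferWu} constructed spreading components for equations with explicitly time-dependent interactions. Theorem~\ref{T:main} produces one for the autonomous pure-power equation.

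The proof of Theorem~\ref{T:ext} draws on the work of Killip, Masaki, Murphy, and Visan \cite{KMMV} on radial solutions that stay bounded in $\dot H^{s_c}$. Their rigidity argument exploits the fact that a radial wave far from the origin is one-dimensional and weakly coupled. By a weighted Strichartz estimate, the effect of the nonlinearity at radius $\rho$ over a time $\tau$ is measured by
\begin{equation}\label{strength}
\tau^{1-\frac p4}\rho^{-\frac{(d-1)p}2}=(\tau/\rho^\beta)^{1-\frac p4}.
\end{equation}
They use this along outgoing and incoming rays to gain regularity. For the powers they consider, this rules out almost periodic solutions whose frequency cascades to zero.

When $\beta>1$, the quantity \eqref{strength} is small along every ray, and this leads to Theorem~\ref{T:ext}. On the other hand, it is large on a shell of radius $R(t)$ with $R^\beta\ll t$, and such a shell has time to bind into a one-dimensional soliton. Heuristically, conservation of mass fixes its width to be $\lambda\sim R^{\beta/2}$, and its energy is
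\[
\tfrac m2\bigl(v^2-\nu^2\lambda^{-2}\bigr),\qquad\text{where}\quad\dot R=2v\quad\text{and}\quad\nu^2:=\tfrac{4-p}{4+p}.
\]
Positive energy gives $R\sim t$, which is consistent with $R^\beta\ll t$ when $\beta<1$. Zero energy gives $R\sim t^{2/(2+\beta)}$, which is consistent with it when $\beta<2$. In the latter case $\|\nabla u(t)\|_{L^2}\to0$ while the mass is conserved, so $\|u(t)\|_{\dot H^{s_c}}\to\infty$. Thus a cascade to zero frequency does occur once the critical bound assumed in \cite{KMMV} is dropped.

The closest earlier construction is the \emph{collapsing} ring of Merle, Rapha\"el, and Szeftel \cite{MRS}, a blowup solution for mass-supercritical powers. It was predicted in \cite{FGW}; see also \cite{HPR}. The expansion of the profile in Section~\ref{S:approx} follows their method, and the zero-energy law above is their law of collapse, read in the regime $\beta<2$. Solving backward from an accurate approximate solution is an idea that goes back to \cite{Merle,Martel}. In our range the nonlinearity is rough, and it is not even $C^2$ when $p\leq1$. We therefore use the energy method only for the linearized equation, where it gives a polynomial bound on the propagator in $L^2$. The nonlinear problem is then handled with Strichartz estimates.

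Section~\ref{S:not} fixes notation and recalls facts about $Q$ and about radial waves. We build the approximate ring in Section~\ref{S:approx} and bound the linearized flow around it in Section~\ref{S:lin}. Theorem~\ref{T:main} and Corollary~\ref{C:main} are proved in Section~\ref{S:exist}, and Theorem~\ref{T:ext} in Section~\ref{S:ext}.

\section{Notation and preliminary lemmas}\label{S:not}

The notation $X\lesssim Y$ means $X\leq CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. We use the real inner product $\langle f,g\rangle=\Re\int f\bar g$. Let $F(z)=|z|^pz$. Its derivative
\[
F'(z)w=(1+\tfrac p2)|z|^pw+\tfrac p2|z|^{p-2}z^2\bar w
\]
is real-linear and symmetric. With $p_1=\min\{p,1\}$, we have
\begin{equation}\label{taylor}
|F(z+w)-F(z)-F'(z)w|\lesssim|w|^{1+p_1}+|w|^{1+p}\qquad\text{for }|z|\leq1.
\end{equation}
We take for granted the usual Strichartz estimates and the global well-posedness of \eqref{nls} in $L^2$, $H^1$, and $\Sigma$; see \cite{Caz}.

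\subsection{The one-dimensional ground state}
The function
\[
Q(y)=\bigl(\tfrac{p+2}2\bigr)^{1/p}\sech^{2/p}\bigl(\tfrac{py}2\bigr)
\]
solves $Q''-Q+Q^{p+1}=0$. It obeys $Q\sim e^{-|y|}$ and $|Q^{(j)}|\lesssim_jQ$. Put
\[
L_+=-\partial_y^2+1-(p+1)Q^p,\qquad L_-=-\partial_y^2+1-Q^p,\qquad\Lambda=\tfrac2p+y\partial_y.
\]
The kernels of $L_+$ and $L_-$ are spanned by $Q'$ and $Q$, respectively, and
\begin{equation}\label{ident}
\|Q'\|_2^2=\tfrac p{4+p}\|Q\|_2^2,\quad\langle\Lambda Q,Q\rangle=\tfrac{4-p}{2p}\|Q\|_2^2,\quad\langle yQ,Q'\rangle=-\tfrac12\|Q\|_2^2.
\end{equation}

\begin{lemma}[Coercivity, \cite{Wein}]\label{L:wein}
Let $0<p<4$. There are $c,C>0$ such that every $g=g_1+ig_2\in H^1(\R)$ satisfies
\[
\langle L_+g_1,g_1\rangle+\langle L_-g_2,g_2\rangle\geq c\|g\|_{H^1}^2-C\sum_{e\in\{iQ,\,\Lambda Q,\,iyQ,\,Q'\}}\langle g,ie\rangle^2.
\]
\end{lemma}

Let $\Y$ be the space of smooth $f:\R\to\mathbb C$ such that $f/Q$ and all its derivatives grow at most polynomially.

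\begin{lemma}[Solvability]\label{L:solv}
If $g\in\Y$ is real and orthogonal to $\ker L_\pm$, then $L_\pm f=g$ has a real solution $f\in\Y$.
\end{lemma}

\begin{proof}
The Fredholm alternative gives a solution $f\in H^2$. It satisfies $f=\frac12e^{-|\cdot|}*(g+c_\pm Q^pf)$ for a constant $c_\pm$. Each substitution into this formula improves the exponential decay rate of $f$ by $p$, until we reach $|f|\lesssim\langle y\rangle^Ce^{-|y|}$. The same formula then bounds $f'$, and the equation bounds the higher derivatives.
\end{proof}

\subsection{Radial estimates}
For radial $f$ and $d\geq2$, we have the radial Sobolev inequality $|x|^{\frac{d-1}2}|f(x)|\lesssim\|f\|_{H^1}$. The estimate behind \eqref{strength} is the following.

\begin{lemma}[Weighted Strichartz, {\cite{KVZ}, \cite[Section~2.3]{KMMV}}]\label{L:WS}
Let $d\geq2$. For radial $w$ on $I\times\R^d$,
\[
\bigl\||x|^{\frac{d-1}2}w\bigr\|_{L^4_tL^\infty_x}\lesssim\|w\|_{L^\infty_tL^2_x}+\|(i\partial_t+\Delta)w\|_{L^1_tL^2_x}.
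\]
\end{lemma}

The references state this for free waves. The version above follows by Minkowski's inequality.

\section{The approximate ring}\label{S:approx}

\subsection{The profile}
Given $\lambda,R,v>0$ and $\theta\in\R$, we write
\[
q=(\log\lambda,\log R,\log v,\theta),\qquad y=\tfrac{|x|-R}\lambda,\qquad\alpha=\tfrac\lambda R,\qquad b=\tfrac{\lambda^2v}R,
\]
and we define
\[
[T_qU](x)=\lambda^{-\frac2p}e^{i\theta+iv(|x|-R)}U(y).
\]
The parameters will obey
\begin{equation}\label{ode}
\dot\lambda=\frac{P_1}\lambda,\qquad\dot R=2v,\qquad\dot v=\frac{P_2}{\lambda^3},\qquad\dot\theta=v^2+\lambda^{-2},
\end{equation}
where $P_1,P_2$ are real polynomials in $(\alpha,b)$ without constant term. We abbreviate \eqref{ode} as $\dot q=X(q)$. It implies
\begin{equation}\label{ab}
\lambda^2\dot\alpha=\alpha(P_1-2b),\qquad\lambda^2\dot b=2b(P_1-b)+\alpha P_2.
\end{equation}

Let $U=U(y;\alpha,b)$ and $W=T_qU$. As $|x|=R(1+\alpha y)$, a direct computation gives the following identity in $(q,x)$:
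\begin{equation}\label{Weq}
iX\cdot\partial_qW+\Delta W+F(W)=\lambda^{-2}T_q\E[U],
\end{equation}
where
\begin{align*}
\E[U]&=U''-U+F(U)+\frac{(d-1)(\alpha U'+ibU)}{1+\alpha y}-iP_1\Lambda U-P_2\,yU\\
&\quad+i\alpha(P_1-2b)\partial_\alpha U+i\bigl(2b(P_1-b)+\alpha P_2\bigr)\partial_bU.
\end{align*}

\begin{lemma}[Formal solution]\label{L:formal}
For each $N\geq1$ there are polynomials
\[
P_1=\beta b+O(\alpha^2+b^2),\qquad P_2=-\beta\nu^2\alpha+O(\alpha^2+b^2),
\]
and a polynomial $V$ in $(\alpha,b)$ with coefficients in $\Y$ and constant term $Q$, such that the Taylor expansion of $\E[V]$ in $(\alpha,b)$ vanishes through order $N$.
\end{lemma}

\begin{proof}
Let $V_j$, $P_{1,j}$, $P_{2,j}$ denote the homogeneous parts of degree $j$. Since $Q>0$ and $F$ is real-analytic near $1$, the Taylor coefficients of $F(V)=Q^{p+1}F(V/Q)$ belong to $\Y$. The part of $\E[V]$ of degree zero vanishes. The part of degree $j\geq1$ is
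\[
-L_+\Re V_j-iL_-\Im V_j-iP_{1,j}\Lambda Q-P_{2,j}\,yQ+G_j.
\]
Here $G_j$ has coefficients in $\Y$ and involves only the parts of $V,P_1,P_2$ of degree less than $j$. This uses the fact that the right-hand sides in \eqref{ab} vanish to second order.

By \eqref{ident}, we may define $P_{1,j}$ and $P_{2,j}$ by
\[
P_{1,j}\langle\Lambda Q,Q\rangle=\langle\Im G_j,Q\rangle,\qquad P_{2,j}\langle yQ,Q'\rangle=\langle\Re G_j,Q'\rangle.
\]
Lemma~\ref{L:solv} then provides $V_j$. Finally, $G_1=(d-1)(\alpha Q'+ibQ)$, so \eqref{ident} gives $P_{1,1}=\beta b$ and $P_{2,1}=-\beta\nu^2\alpha$.
\end{proof}

Fix a cutoff $0\leq\chi\leq1$ that equals one on $[-1,1]$, is supported in $[-2,2]$, and has all of its positive powers smooth. From now on,
\[
\ell=(\log b)^2,\qquad U=\chi(y/\ell)V,\qquad W=T_qU,\qquad\cR=\lambda^{-2}T_q\E[U].
\]
Suppose that $0<\alpha\lesssim b$ and that $b$ is small, depending on $N$. Let $\partial$ stand for any of $1$, $\partial_y$, $\alpha\partial_\alpha$, $b\partial_b$. On $|y|\leq2\ell$ we have $|\alpha y|\ll1$ and
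\begin{equation}\label{VQ}
|\partial(V/Q-1)|\lesssim_Nb\,\ell^{C_N}.
\end{equation}
Taylor's theorem therefore gives $|\partial\E[V]|\lesssim_Nb^{N+1}\ell^{C_N}$ there. The terms created by the cutoff are $O_N(\ell^{C_N}e^{-\ell})$, and $e^{-\ell}$ is smaller than any power of $b$. Hence $\E[U]$ is supported in $|y|\leq2\ell$, and
\begin{equation}\label{Esmall}
\|\partial\E[U]\|_{L^2(dy)}\leq b^N.
\end{equation}

\subsection{The parameters}
Through the end of Section~\ref{S:exist}, \emph{implicit constants depend only on $d,p,m,E_0$}. All estimates are asserted for $t\geq T_0$. The time $T_0$, and the rate of any $o(1)$, may also depend on $N$.

Set
\[
\gamma=1-\kappa\beta>0,\qquad\mu=\lambda R^{-\beta/2},\qquad\tv=v-\tfrac R{2t},
\]
and define $\mu_\infty>0$ by $|\mathbb S^{d-1}|\,\mu_\infty^{1-4/p}\|Q\|_2^2=m$.

\begin{lemma}[The trajectory]\label{L:traj}
There is a solution to \eqref{ode} on $[T_0,\infty)$ such that $\mu\to\mu_\infty$, $v^2\to2E_0/m$, and $t^{-\kappa}R$ has a positive limit independent of $N$. It satisfies
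\begin{gather}
\lambda^{-1}\lesssim v\sim R/t\lesssim1,\qquad\alpha\lesssim b\sim\lambda^2/t\sim t^{-\gamma},\label{p1}\\
|\dot\lambda/\lambda|+|\dot\alpha/\alpha|+|\dot b/b|\lesssim t^{-1},\qquad|\tv^{(j)}|\lesssim t^{-j}\lambda^{-1}\quad(j=0,1,2).\label{p2}
\end{gather}
Moreover, $\partial_{q_4}X=0$, and along this solution
\begin{equation}\label{p3}
|\partial_qX^l|\lesssim t^{-1}\quad(l=1,2,3),\qquad|\partial_qX^4|\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
With $R$ as the independent variable, \eqref{ode} becomes
\begin{equation}\label{odeR}
R\frac{d}{dR}\log\mu=\frac{P_1-\beta b}{2b},\qquad R\frac d{dR}v^2=\frac{P_2}{\alpha\lambda^2}.
\end{equation}

In case (b) we have $\beta<1$. For $(\mu,v^2)$ near $(\mu_\infty,2E_0/m)$, the right-hand sides in \eqref{odeR} and their derivatives in $(\mu,v^2)$ are $O_N(R^{\beta-1}+R^{-\beta})$. We integrate from $R=\infty$ and apply the contraction mapping principle.

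In case (a) we use the unknown $w=\lambda^2v^2-\nu^2$. Then $\alpha=\mu R^{\frac\beta2-1}$, $b=\alpha\sqrt{w+\nu^2}$, and
\[
R\frac{dw}{dR}=\beta w+\frac{P_1-\beta b}b(w+\nu^2)+\frac{P_2+\beta\nu^2\alpha}\alpha=:\beta w+\mathcal F.
\]
For $(\mu,w)$ near $(\mu_\infty,0)$, both $\mathcal F$ and the first right-hand side in \eqref{odeR} are $O_N(R^{\frac\beta2-1})$, as are their derivatives in $(\mu,w)$. Since $\beta<2$, we can again solve from infinity by contraction, using
\[
w(R)=-\int_R^\infty\bigl(\tfrac R\rho\bigr)^\beta\mathcal F(\rho)\,\tfrac{d\rho}\rho.
\]
Thus $\mu\to\mu_\infty$ and $\lambda v\to\nu$.

In either case we recover $t$ from $dt=dR/2v$. This gives the asymptotics of $R$ and \eqref{p1}. For large $t$ we have $|P_1|+|P_2|\lesssim b$, and the same bound holds after applying $\alpha\partial_\alpha$ or $b\partial_b$. With \eqref{ab}, this gives \eqref{p3}, the first part of \eqref{p2}, and
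\[
|\dot v|+t|\ddot v|\lesssim(t\lambda)^{-1}.
\]
Finally, $\frac d{dt}(t\tv)=t\dot v$. As $\lambda$ is comparable to a power of $t$ less than $\frac12$, integration yields $|\tv|\lesssim\lambda^{-1}$. The bounds on the derivatives of $\tv$ follow from $\dot\tv=\dot v-\tv/t$.
\end{proof}

We now evaluate $W$ and $\cR$ along this trajectory. Since $\lambda^{1-4/p}R^{d-1}=\mu^{1-4/p}$, we have
\begin{equation}\label{Tnorm}
\|T_qg\|_{L^2(\R^d)}^2=|\mathbb S^{d-1}|\,\mu^{1-\frac4p}\int|g(y)|^2(1+\alpha y)^{d-1}\,dy.
\end{equation}
It follows that
\begin{equation}\label{Wbds}
\|W\|_{H^2}\lesssim1,\quad\|W\|_{L^\infty}\to0,\quad M(W)\to m,\quad E(W)\to E_0.
\end{equation}
A derivative in $q$ costs at most a factor $t^2$. So, given $K$, we may choose $N$ such that \eqref{Weq} and \eqref{Esmall} yield
\begin{equation}\label{R}
(i\partial_t+\Delta)W+F(W)=\cR,\qquad\|\cR\|_{L^2}+\|\partial_q\cR\|_{L^2}\leq t^{-K}.
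\end{equation}

\section{The linearized flow}\label{S:lin}

Let $\cL=i\partial_t+\Delta+F'(W)$, and let $S(t,s)$ be the real-linear propagator for $\cL\eps=0$. The coefficients of $F'(W)$ are smooth and compactly supported in $x$, so $S(t,s)$ preserves the radial Schwartz class. This section is devoted to the following bound.

\begin{proposition}[Polynomial growth]\label{P:lin}
There is $A=A(d,p,m,E_0)$, independent of $K\geq3$, such that for all radial $\eps_0\in L^2$ and all $s,t\geq T_0$,
\[
\|S(t,s)\eps_0\|_{L^2}\lesssim\max\{s,t\}^A\|\eps_0\|_{L^2}.
\]
\end{proposition}

Throughout the section, $\eps$ is a radial Schwartz solution to $\cL\eps=0$.

\subsection{A moving frame}
Fix a real $\zeta\in C_c^\infty((-2,2))$ with $\zeta(z)=z$ for $|z|\leq1$. For a small $\delta>0$, to be chosen in Lemma~\ref{L:coer}, set
\[
h=\delta t^{1-\frac{\kappa\beta}2}\sim\frac{\delta t}\lambda,\qquad z=\frac{|x|-R}h,\qquad\phi=\theta+\frac{|x|^2-R^2}{4t}+\tv h\zeta(z).
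\]
By \eqref{p1}, $h\lesssim\delta R$. So the last term in $\phi$ is supported in $|x|\geq R/2$, and $\phi$ is smooth. Also $h/\lambda\sim\delta/b\gg\ell$. Hence on $|y|\leq4\ell$ we have $|z|\leq1$ and $\phi=\theta+v(|x|-R)+\lambda^2y^2/4t$. In particular,
\begin{equation}\label{tW}
\widetilde W:=e^{-i\phi}W=\lambda^{-\frac2p}e^{-i\lambda^2y^2/4t}\,U.
\end{equation}

Using \eqref{ode}, we compute $\partial_t\phi+|\nabla\phi|^2=\lambda^{-2}+\cV$, where
\begin{equation}\label{V}
\cV=\tv^2\bigl(1-\zeta'(z)\bigr)^2+\tfrac d{dt}(\tv h)\,\zeta(z)+\tv\bigl(\tfrac ht-\dot h\bigr)z\zeta'(z).
\end{equation}
By \eqref{p2}, there is a constant $C$, independent of $\delta$, such that
\begin{equation}\label{Vbds}
-C\delta\lambda^{-2}\leq\cV\leq C\lambda^{-2}.
\end{equation}

Let $\ba=2\nabla\phi$ and $D=\partial_t+\ba\cdot\nabla$. Then $f=e^{-i\phi}\eps$ solves
\begin{equation}\label{feq}
i\bigl(D+\tfrac12\dv\ba\bigr)f=Hf,\qquad H=-\Delta+\cA,\qquad\cA=\lambda^{-2}+\cV-F'(\widetilde W).
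\end{equation}
We regard $\cA(t,x)$ as a real symmetric $2\times2$ matrix, and we measure $f$ by
\[
\|f\|_*^2=\|\nabla f\|_{L^2}^2+\lambda^{-2}\|f\|_{L^2}^2.
\]

\subsection{The null directions}
For $1\leq j\leq4$, define
\[
Z_j=\partial_{q_j}W,\qquad\omega_j=\langle\eps,iZ_j\rangle,\qquad\Omega^2=\omega_1^2+\omega_2^2+\omega_3^2+t^2\omega_4^2.
\]
As $\|Z_j\|_{L^2}\lesssim t$ and $Z_4=iW$, we have $\Omega\lesssim t\|f\|_{L^2}$.

\begin{lemma}[Lower bound]\label{L:coer}
If $\delta=\delta(d,p,m,E_0)$ is small enough, then
\[
G:=\langle Hf,f\rangle+\Omega^2\gtrsim\|f\|_*^2+\Omega^2.
\]
\end{lemma}

\begin{proof}
Choose smooth functions $\chi_1,\chi_2$ of $y/\ell$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ on $|y|\leq2\ell$ and $\chi_1=0$ on $|y|\geq4\ell$. Then
\[
\langle Hf,f\rangle=\sum_{j=1,2}\langle H\chi_jf,\chi_jf\rangle+O(\ell^{-2})\|f\|_*^2.
\]
Since $W$ vanishes on the support of $\chi_2$, \eqref{Vbds} gives $\langle H\chi_2f,\chi_2f\rangle\geq\frac12\|\chi_2f\|_*^2$.

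View $\chi_1f$ as a function $g=g_1+ig_2$ of $y\in\R$. On its support, integration in $x$ is integration against $(1+o(1))\mathfrak m\,dy$, where $\mathfrak m=|\mathbb S^{d-1}|R^{d-1}\lambda\sim\lambda^{4/p}$. By \eqref{VQ} and \eqref{tW}, $\lambda^2F'(\widetilde W)-F'(Q)\to0$ uniformly. Together with \eqref{Vbds}, this gives
\[
\langle H\chi_1f,\chi_1f\rangle\geq\mathfrak m\lambda^{-2}\Bigl[\langle L_+g_1,g_1\rangle+\langle L_-g_2,g_2\rangle-(C\delta+o(1))\|g\|_{H^1}^2\Bigr].
\]

Next, differentiating $W=T_qU$ gives
\begin{align*}
Z_4&=T_q[iQ+o(1)],&(\lambda v)^{-1}Z_3&=T_q[iyQ+o(1)],\\
-Z_1&=T_q[\Lambda Q+o(1)],&-\alpha Z_2-\lambda vZ_4&=T_q[Q'+o(1)].
\end{align*}
Each bracket is supported in $|y|\leq2\ell$, and the errors are measured in $L^2(dy)$. By \eqref{p1}, $\alpha+(\lambda v)^{-1}\lesssim1$ and $\lambda v\lesssim t$. Pairing $\eps$ with $i$ times these four functions therefore yields
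\[
\mathfrak m\langle g,ie\rangle^2\lesssim\Omega^2+o(1)\|f\|_{L^2}^2\qquad\text{for }e\in\{iQ,\Lambda Q,iyQ,Q'\}.
\]
For small $\delta$, Lemma~\ref{L:wein} now gives $\langle Hf,f\rangle\geq c\|f\|_*^2-C\lambda^{-2}\Omega^2$. The claim follows because $\lambda\to\infty$.
\end{proof}

We fix this value of $\delta$ and allow constants to depend on it.

\begin{lemma}[Slow variation]\label{L:slow}
If $K\geq3$, then $|\dot G|\lesssim t^{-1}\bigl(\|f\|_*^2+\Omega^2\bigr)$.
\end{lemma}

\begin{proof}
Using \eqref{feq} and $\langle Hf,iHf\rangle=0$, and integrating by parts, we find
\begin{equation}\label{dH}
\frac d{dt}\langle Hf,f\rangle=-2\sum_{j,k}\langle(\partial_j\ba_k)\partial_kf,\partial_jf\rangle-\langle f\,\nabla\dv\ba,\nabla f\rangle+\langle(D\cA)f,f\rangle.
\end{equation}
Now $\ba=\frac xt+2\tv\zeta'(z)\frac x{|x|}$. As $|\tv|/h\lesssim t^{-1}$ and $\lambda\lesssim h\lesssim R$, we have
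\[
|\nabla\ba|\lesssim t^{-1},\qquad|\nabla\dv\ba|\lesssim(t\lambda)^{-1}.
\]

It remains to bound $D\cA$. On $|z|\leq2$,
\[
Dz=\bigl(\tfrac1t-\tfrac{\dot h}h\bigr)z+\tfrac{2\tv}h\bigl(\zeta'(z)-1\bigr)=O(t^{-1}).
\]
So \eqref{V} and \eqref{p2} give $|D\cV|\lesssim t^{-1}\lambda^{-2}$ everywhere. On the support of $W$, we have $Dy=(\frac1t-\frac{\dot\lambda}\lambda)y$. By \eqref{tW}, the entries of $F'(\widetilde W)$ have the form
\[
\lambda^{-2}\chi^p(y/\ell)\,Q^p(y)\,\Psi\bigl(e^{-i\lambda^2y^2/4t}\,V/Q\bigr),
\]
with $\Psi$ a fixed function that is smooth near $1$. By \eqref{VQ} and \eqref{p2}, the argument of $\Psi$ is $1+o(1)$, and $D$ of it is $o(t^{-1})$. As $\langle y\rangle Q^p$ is bounded, we conclude that $|D\cA|\lesssim t^{-1}\lambda^{-2}$. Thus \eqref{dH} is $O(t^{-1})\|f\|_*^2$.

We turn to $\Omega$. Differentiating the identity \eqref{Weq} in $q_j$ gives
\[
\cL Z_j=\partial_{q_j}\cR-i\sum_l(\partial_{q_j}X^l)Z_l.
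\]
As $\Delta+F'(W)$ is symmetric, $\frac d{dt}\langle\eps,iZ\rangle=\langle\eps,\cL Z\rangle$ for any test function $Z$. Hence
\[
\dot\omega_j=\langle\eps,\partial_{q_j}\cR\rangle-\sum_l(\partial_{q_j}X^l)\,\omega_l.
\]
The sum vanishes when $j=4$, and it is $O(\Omega/t)$ otherwise by \eqref{p3}. From \eqref{R} and $\|\eps\|_{L^2}\lesssim t^{1/2}\|f\|_*$, we obtain
\[
\bigl|\tfrac d{dt}\Omega^2\bigr|\lesssim t^{-1}\Omega^2+t^{\frac32-K}\Omega\|f\|_*.
\]
This suffices when $K\geq3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:lin}]
The two lemmas give $|\dot G|\leq Ct^{-1}G$, with $C$ independent of $K$. Moreover,
\[
t^{-1}\|f\|_{H^1}^2\lesssim G\lesssim t^2\|f\|_{H^1}^2.
\]
Let $\widetilde S(t,s)=e^{-i\phi(t)}S(t,s)e^{i\phi(s)}$. Gronwall's inequality, applied in either time direction, bounds $\widetilde S(t,s)$ on $H^1_{\rm rad}$ by a multiple of $\max\{s,t\}^A$.

The form $\langle\eps_1,i\eps_2\rangle$ is conserved by the linearized flow. Therefore
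\[
\langle\widetilde S(t,s)f,ig\rangle=\langle f,i\widetilde S(s,t)g\rangle,
\]
and by duality the same bound holds on $H^{-1}_{\rm rad}$. Interpolating between these two real Hilbert spaces gives the bound on $L^2_{\rm rad}$.
\end{proof}

\section{The ring solutions}\label{S:exist}

\begin{proof}[Proof of Theorem~\ref{T:main}]
With $A$ as in Proposition~\ref{P:lin}, choose $K\geq16$ such that $p_1K/2\geq A+2$. Then choose $N$ so that \eqref{R} holds. We may assume that $T_0$ is an integer.

For each integer $n>T_0$, let $u_n\in C(\R;\Sigma)$ be the radial solution to \eqref{nls} with $u_n(n)=W(n)$. The difference $\eps=u_n-W$ satisfies $\eps(n)=0$ and
\begin{equation}\label{epseq}
\cL\eps=-\cR-\bigl[F(W+\eps)-F(W)-F'(W)\eps\bigr].
\end{equation}
We bound $\eps$ on $[T_0,n]$, uniformly in $n$.

\emph{Step 1: the bound in $L^2$.} We claim that $\|\eps(s)\|_{L^2}\leq s^{-K/2}$ for all integers $s\in[T_0,n]$. We argue by downward induction, so assume this at the times $s+1,\dots,n$.

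Let $s\leq l<n$. As $F'(W)$ is uniformly small, the Strichartz estimates hold for $\cL$ on $[l,l+1]$. We use the admissible pairs with spatial exponents $2$, $p_1+2$, and $p+2$, and we denote the corresponding norm by $\|\cdot\|_l$. Since $p<\frac4d$, \eqref{taylor} and H\"older's inequality bound the bracket in \eqref{epseq}, in the dual spaces, by
\[
\|\eps\|_l^{1+p_1}+\|\eps\|_l^{1+p}.
\]
A continuity argument starting from time $l+1$ then gives $\|\eps\|_l\lesssim l^{-K/2}$. A second application of the Strichartz estimates gives
\[
\eps(l)=S(l,l+1)\eps(l+1)+e_l,\qquad\|e_l\|_{L^2}\lesssim l^{-(1+p_1)K/2}.
\]
Hence $\eps(s)=\sum_{l=s}^{n-1}S(s,l)e_l$, and Proposition~\ref{P:lin} yields
\[
\|\eps(s)\|_{L^2}\lesssim\sum_{l\geq s}l^{A-(1+p_1)K/2}\lesssim s^{-1-K/2}.
\]
This closes the induction when $T_0$ is large. The bound on $\|\eps\|_l$ now shows that $\|\eps(t)\|_{L^2}\lesssim t^{-K/2}$ for all $t\in[T_0,n]$.

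\emph{Step 2: the bound in $H^1$.} By \eqref{Wbds} and \eqref{R}, $|\frac d{dt}E(W)|\lesssim t^{-K}$. Since $E(u_n)=E(W(n))$, it follows that $|E(W+\eps)-E(W)|\lesssim t^{1-K}$. On the other hand,
\[
E(W+\eps)-E(W)=\tfrac12\|\nabla\eps\|_{L^2}^2+O\bigl(\|\eps\|_{L^2}+\|\eps\|_{L^{p+2}}^{p+2}\bigr).
\]
Because $dp<4$, the Gagliardo--Nirenberg and Young inequalities bound the last term by $\frac14\|\nabla\eps\|_{L^2}^2+C\|\eps\|_{L^2}^2$. Thus
\begin{equation}\label{H1}
\|\eps(t)\|_{H^1}\lesssim t^{-K/4}\qquad\text{for }t\in[T_0,n].
\end{equation}

\emph{Step 3: the bound on the variance.} We have
\[
\Im\bigl(\bar\eps\,[F(u_n)-F(W)]\bigr)=\bigl(|u_n|^p-|W|^p\bigr)\Im(\bar\eps W).
\]
This expression and $\cR$ are both supported in $|x|\lesssim t$. Using \eqref{H1}, we get
\[
\Bigl|\frac d{dt}\|x\eps\|_{L^2}^2\Bigr|\lesssim\|x\eps\|_{L^2}\|\nabla\eps\|_{L^2}+t^{2-\frac K4}\lesssim t^{2-\frac K4}\bigl(1+\|x\eps\|_{L^2}^2\bigr).
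\]
As $K\geq16$ and $\eps(n)=0$, we conclude that $\|x\eps\|_{L^2}\lesssim1$.

\emph{Step 4: passage to the limit.} The sequence $u_n(T_0)$ is bounded in $\Sigma$. A subsequence therefore converges in $L^2$ to a radial element of $\Sigma$. Let $u\in C(\R;\Sigma)$ be the solution with this value at time $T_0$. Continuous dependence in $L^2$ and weak lower semicontinuity give
\[
\|u(t)-W(t)\|_{H^1}\lesssim t^{-K/4}\qquad\text{for all }t\geq T_0.
\]
By \eqref{VQ} and the exponential decay of $Q$, we have $\|W-T_qQ\|_{H^1}\to0$. The values of the mass and energy follow from \eqref{Wbds}, and the asymptotics of $R$ and $\lambda$ follow from Lemma~\ref{L:traj}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
By density and scaling, we may assume that $|g|\leq1$ and that $g$ is supported in the unit ball. We may also replace $u$ by $W$, which is radial and is supported in the shell
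\[
\mathcal S=\bigl\{\bigl||x|-R\bigr|\leq2\lambda\ell\bigr\},\qquad\lambda\ell=o(R).
\]
Let $B$ be the ball of radius $\rho$ centered at $x_0$, and let $\rho_*=(\lambda\ell R)^{1/2}$. By Cauchy--Schwarz, the integral in \eqref{orth} is at most
\[
\|W\|_{L^2(B)}\bigl(\rho^{-d}|B\cap\mathcal S|\bigr)^{1/2}.
\]
If $\rho\leq\rho_*$, then radial symmetry gives $\|W\|_{L^2(B)}^2\lesssim(\rho_*/R)^{d-1}\to0$. If $\rho\geq\rho_*$, then $\rho^{-d}|B\cap\mathcal S|\lesssim\lambda\ell/\rho_*\to0$. This proves \eqref{orth}. The convergence is automatically uniform for $g$ in a compact subset of $L^2$.

Now recall that
\[
|e^{it\Delta}u_+|=(2t)^{-\frac d2}\bigl|\widehat{u_+}\bigl(\tfrac x{2t}\bigr)\bigr|+o_{L^2}(1).
\]
So \eqref{orth} shows that $|u(t)|$ is asymptotically orthogonal to the modulus of each term on the right-hand side of \eqref{SR}. If \eqref{SR} held along a sequence of times, then pairing it with $u(t_n)$ would give $m=0$.
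\end{proof}

\section{The exterior region}\label{S:ext}

In this section we prove Theorem~\ref{T:ext}. Fix a radial solution $u$, and allow constants to depend on $\sup_t\|u(t)\|_{H^1}$. The hypothesis on $p$ says that
\[
\eta:=\tfrac{p(2d-1)}4-1>0.
\]
The same exponent appears in \cite[Section~5]{KMMV}. There the weighted norm is controlled on time intervals of unit length, and summing over these intervals requires $p>\frac2{d-1}$. To reach $\eta>0$, we show that far from the origin this norm stays bounded on long intervals.

\begin{lemma}[Exterior decay]\label{L:extdecay}
For every $\sigma>0$ and all large $t$,
\[
\int_0^\infty\|F(u(s))\|_{L^2(|x|\geq\sigma\max\{s,t\})}\,ds\lesssim_\sigma t^{-\eta}.
\]
\end{lemma}

\begin{proof}
Define
\[
Y(\tau,\rho)=\sup_{|I|=\tau}\bigl\||x|^{\frac{d-1}2}u\bigr\|_{L^4_t(I;L^\infty_x(|x|\geq\rho))}.
\]
If $|I|=\tau\leq\rho$, then H\"older's inequality gives
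\begin{equation}\label{Fext}
\|F(u)\|_{L^1_t(I;L^2_x(|x|\geq\rho))}\lesssim\tau^{1-\frac p4}\rho^{-\frac{(d-1)p}2}Y(\tau,\rho)^p\leq\rho^{-\eta}Y(\tau,\rho)^p.
\end{equation}

Let $2\leq\tau\leq\rho$. We apply Lemma~\ref{L:WS} to $\psi u$, where $\psi$ is a radial cutoff that vanishes on $|x|\leq\rho+\tau$ and equals one on $|x|\geq\rho+2\tau$. The commutator $[\Delta,\psi]u$ is $O(\tau^{-1})$ in $L^2_x$, and hence $O(1)$ in $L^1_tL^2_x$. Using \eqref{Fext} and splitting $I$ in half, we obtain
\[
Y(\tau,\rho+2\tau)\leq C_0+C\rho^{-\eta}\bigl(2Y(\tfrac\tau2,\rho+\tau)\bigr)^p.
\]
By the radial Sobolev inequality, we may also assume that $Y(1,\rho)\leq C_0$. For large $\rho$, induction over dyadic $\tau\leq\rho$ now gives $Y(\tau,\rho+2\tau)\leq2C_0$.

It follows that the left-hand side of \eqref{Fext} is $O(\rho^{-\eta})$ whenever $\rho$ is large and $|I|\lesssim\rho$. We apply this on $[0,t]$ and on the intervals $[2^jt,2^{j+1}t]$, and we sum.
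\end{proof}

As in \cite{KMMV}, we next follow outgoing waves into the future and the remaining waves into the past. We implement this with a decomposition of phase space in the manner of Enss \cite{Enss}.

\begin{proof}[Proof of Theorem~\ref{T:ext}]
Let $u_+$ be the weak limit in $H^1$ of $e^{-is_n\Delta}u(s_n)$ along some sequence $s_n\to\infty$, and fix $\sigma>0$. The function $u(t)-e^{it\Delta}u_+$ is bounded in $H^1$, so its high frequencies are uniformly small in $L^2$. By a partition of unity in frequency, it suffices to show that
\begin{equation}\label{ets}
\langle u(t)-e^{it\Delta}u_+,\varphi(-i\nabla)g\rangle\to0
\end{equation}
uniformly over unit vectors $g\in L^2$ supported in $|x|\geq\sigma t$. Here $\varphi$ is a fixed real bump function supported in a ball $|\xi-\xi_0|\leq\sigma/100$.

Splitting $g$ in two, we may assume that one of the following holds:
\begin{itemize}
\item[(i)] $|\xi_0|\geq\sigma/10$, and $x'\cdot\xi_0\geq0$ for $x'$ in the support of $g$;
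\item[(ii)] $|\xi_0|<\sigma/10$, or $x'\cdot\xi_0\leq0$ for $x'$ in the support of $g$.
\end{itemize}
Let $J=[t,\infty)$ in case (i) and $J=[0,t]$ in case (ii). In both cases, for $s\in J$ and for $x',\xi$ in the supports of $g,\varphi$,
\[
|x'+2(s-t)\xi|\geq\tfrac14|x'|+\tfrac\sigma{10}\max\{s,t\}.
\]

Set $\Phi(s)=e^{i(s-t)\Delta}\varphi(-i\nabla)g$. Non-stationary phase in the kernel of this operator gives, for every $k$,
\begin{equation}\label{nonstat}
|\Phi(s,x)|\lesssim_k\max\{s,t\}^{-k}\qquad\text{when }s\in J\text{ and }|x|\leq\tfrac\sigma{20}\max\{s,t\}.
\end{equation}
In this region we use the boundedness of $F(u)$ in $L^{\frac{p+2}{p+1}}_x$. Outside it we use Lemma~\ref{L:extdecay} and $\|\Phi\|_{L^2}\lesssim1$. This yields
\[
\int_J\Bigl|\frac d{ds}\langle u(s),\Phi(s)\rangle\Bigr|\,ds=\int_J|\langle iF(u(s)),\Phi(s)\rangle|\,ds\lesssim t^{-\eta}.
\]

In case (i), $\langle u(s_n),\Phi(s_n)\rangle\to\langle e^{it\Delta}u_+,\Phi(t)\rangle$, so the pairing in \eqref{ets} is $O(t^{-\eta})$. In case (ii), that pairing equals
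\[
\langle u(0)-u_+,\Phi(0)\rangle+O(t^{-\eta}).
\]
By \eqref{nonstat}, $\Phi(0)$ is negligible on $|x|\leq\sigma t/20$, so this tends to zero uniformly in $g$. This proves \eqref{ets}.
\end{proof}

\end{document}
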